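\documentclass[onecolumn,prd]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cc}{\mathsf c}
\newcommand{\js}{\langle s\rangle}
\newcommand{\inn}{\mathrm{in}}

\begin{document}

\title{Sharp nonlinear stability of the Kaluza-Klein monopole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kaluza-Klein monopole is an asymptotically stable solution of the five-dimensional vacuum Einstein equations in biaxial Bianchi IX symmetry, as suggested by the simulations of Bizo\'n, Chmaj and Gibbons. Smallness is required only in an unweighted Sobolev norm with one derivative more than the energy, which is the order critical for scaling. The perturbed spacetime is causally geodesically complete and converges uniformly to the original monopole. We also prove that a thin enough shell of radiation produces a trapped surface, however small its energy. These shells show that stability fails in every Sobolev norm of lower order.
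\end{abstract}

\maketitle

\section{Introduction}

The Kaluza-Klein (KK) monopole \cite{gps} is the product of the time axis with the Taub-NUT instanton \cite{h},
\begin{equation}\label{tn}
g_0=-dt^2+\Big(1+\frac m\rho\Big)\big(d\rho^2+\rho^2(\sigma_1^2+\sigma_2^2)\big)+m^2\Big(1+\frac m\rho\Big)^{-1}\sigma_3^2 .
\end{equation}
Here $\sigma_i$ are left-invariant one-forms on $S^3$ such that $\frac14\sum\sigma_i^2$ is the unit round metric. This is a regular static vacuum metric on $\mathbb R\times\mathbb R^4$, and a basic example of a BPS state.

Bizo\'n, Chmaj and Gibbons \cite{bcg} studied its perturbations in the biaxial Bianchi IX class of \cite{bcs}. They showed that the linearized operator has no negative eigenvalues. They also found numerically that weak perturbations disperse, while strong ones produce a black hole. Lipert \cite{l} obtained similar numerical results in $6+1$ dimensions. We know of no proof of either nonlinear statement.

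The closest theorems concern other backgrounds. Dafermos and Holzegel \cite{dh} proved orbital stability of the five-dimensional Schwarzschild metric in Bianchi IX symmetry, and Holzegel \cite{ho} proved its asymptotic stability in the biaxial case. Both work outside a horizon, so they do not meet the centre, where the equations are energy supercritical. Stability is also known for the flat KK vacuum \cite{w} and for certain other products of Minkowski space with a compact manifold \cite{abwy}. The monopole is not a small perturbation of any of these.

We prove two theorems in the symmetry class of \cite{bcg}. Let $E_k$ be the norm, defined below, that measures $k$ derivatives of the perturbation in the energy space. Theorem~\ref{small} says that the monopole is asymptotically stable under regular perturbations with small $E_1$. Higher norms may be arbitrarily large, and no weighted falloff is assumed. Theorem~\ref{large} gives smooth untrapped data that collapse although $E_\sigma$ is arbitrarily small, for any given $0\le\sigma<1$. Thus the order of the norm in Theorem~\ref{small} is optimal, and collapse does not require a large energy.

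Several ideas are borrowed. We complete squares in the manner of the Bogomolny bounds for KK solitons \cite{gp}, and we use the zero mode found in \cite{bcg}. Decay comes from a Morawetz multiplier \cite{mo}, a method applied to this system in \cite{ho}. Stability under a scale-invariant smallness condition \cite{c93} and trapping by a short pulse \cite{c91} go back to Christodoulou.

\section{Preliminaries}

The metrics considered are
\begin{equation}\label{ansatz}
g=-Ae^{-2\delta}dt^2+A^{-1}dr^2+\tfrac14r^2\big(e^{2B}(\sigma_1^2+\sigma_2^2)+e^{-4B}\sigma_3^2\big),
\end{equation}
where $A,\delta,B$ depend on $(t,r)$ and $\delta(t,0)=0$. Primes and dots stand for $\partial_r$ and $\partial_t$. Put $\kappa=Ae^{-\delta}$, $P=\dot B/\kappa$ and $U=\frac13(4e^{-2B}-e^{-8B})$. The vacuum equations \cite{bcs,bcg} are
\begin{gather}
(r^2A)'=2rU-2r^3A(P^2+B'^2),\qquad (r^2\kappa)'=\frac{2r\kappa U}{A},\qquad
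r^3\dot P=(\kappa r^3B')'+\frac{\kappa rU_B}{2A},\label{sys}\\
\mathcal C:=\dot A+4rA\dot BB'=0.\nonumber
\end{gather}
Differentiating the first equation in $t$ and using the other two gives $(r^2e^{-\delta}\mathcal C)'=0$. With a regular centre it therefore suffices to solve (\ref{sys}).

For $e^{-3B}<4$ define
\[
w=\tfrac13(4e^{-B}-e^{-4B}),\qquad K=-\frac{w_B}{2w}=\frac{2(1-e^{-3B})}{4-e^{-3B}},\qquad\text{so that}\quad U=w^2(1-K^2).
\]
Set $A=w^2(1-\mu)$, $\lambda=\mu/(1-\mu)$, $z=rB'-K$ and $Q=z^2+r^2P^2$. Then (\ref{sys}) becomes
\begin{equation}\label{bog}
\begin{gathered}
r\mu'=2(1-\mu)Q-2(1-K^2)\mu,\qquad r(\ln\kappa)'=-2K^2+2\lambda(1-K^2),\\
r^2\dot P/\kappa=rz'+(K_B+2-2K^2)z+\lambda\big(2(1-K^2)z-KK_B\big).
\end{gathered}
\end{equation}
The monopole has $z=P=\mu=0$ and $\kappa=w$. We mark its quantities by a subscript $0$ and take $m=1$. Let $s$ be its radial arclength, $y=e^{-3B_0}=(1+\rho)^{-1}$, $n=r_s/r$ and $\Theta=r^3K_0^2$. Then $r_s=w_0$ and
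\begin{equation}\label{bg}
y_s=-y^2\sqrt{1-y},\qquad K_0=\frac{2(1-y)}{4-y},\qquad n=\frac{y(4-y)}{6\sqrt{1-y}},\qquad \Theta=\frac{32(1-y)^{7/2}}{y^2(4-y)^2}.
\end{equation}
With $\js=(1+s^2)^{1/2}$ we have $y\simeq\js^{-1}$, $K_0\simeq s^2\js^{-2}$, $n\simeq1/s$ and $\Theta\simeq s^7\js^{-5}$.

The function $K_0=rB_0'$ is the zero mode of \cite{bcg}. We factor it out by writing
\[
h=B-B_0=K_0\phi,\qquad P=K_0\Pi/w_0,\qquad \kappa=\gamma w_0 .
\]
Let $R=K-K_0-K_{B,0}h$ and $\tilde R=K_B-K_{B,0}-K_{BB,0}h$. Then $z=K_0\chi/n$, where $\chi=\phi_s-nR/K_0$. Using $rR'=(K_B-K_{B,0})rh'+K_0\tilde R$ in (\ref{bog}), we obtain
\begin{gather}
\phi_t=\gamma\Pi,\qquad \Pi_t=\gamma\cL\phi+\gamma_s\phi_s+\gamma F,\qquad \cL=\Theta^{-1}\partial_s\Theta\partial_s,\label{main}\\
F=-\frac{n^2}{K_0}\Big[(K_B-K_{B,0})K_{B,0}h+K_0\tilde R+(K_B+2-2K^2)R+\lambda\big(2(1-K^2)R+KK_B\big)\Big].\label{F}
\end{gather}
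The metric functions are determined on each slice by
\begin{gather}
\mu=\frac{2e^{-J}}{r^2w_0}\int_0^se^{J}(\Pi^2+\chi^2)\Theta\,ds,\qquad J=2\int_0^sn(K_0^2-K^2+Q)\,ds,\label{mu}\\
\ln\gamma=2\int_0^sn\big(K_0^2-K^2+\lambda(1-K^2)\big)ds.\label{gam}
\end{gather}
Thus $(\phi,\Pi)$ are the free data.

Since $\Theta\simeq s^7$ near the centre, we view functions of $s$ as radial functions on $\mathbb R^8$, with $s=|x|$. By (\ref{bg}), $\sqrt{1-y}$ extends to an odd smooth function of $s$. Hence $y$, $sn$, $K_0/s^2$ and $\Theta/s^7$ are smooth on $\mathbb R^8$. We extend $\cL$ to nonradial functions as $\Delta+(\Theta_s/\Theta-7/s)\partial_s$. Its first-order coefficients are smooth and bounded, and all their derivatives are $O(\js^{-2})$.

Integrals without a differential, the $L^2$ norm $\|\cdot\|$ and the norms $H^k$ refer to the measure $\Theta\,ds$ times the normalized measure on $S^7$. Derivatives are Cartesian. Define
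\[
Z=(\Pi,\nabla\phi),\qquad E_k=\|Z\|_{H^k},
\]
and let $\cH_k$ be the completion of radial $C_c^\infty$ pairs $(\phi,\Pi)$ in the norm $E_k$. Up to a constant, $E_0^2$ is the linearized energy. If a perturbation $h$ of fixed amplitude is concentrated at the centre on a scale $\ell\to0$, then $E_k$ scales like $\ell^{1-k}$. So $E_1$ is critical.

We call $s\le1$ the inner region, with $L^2$ norm $\|\cdot\|_\inn$, and $s\ge1$ the outer region. We use Hardy's inequalities
\begin{equation}\label{hardy}
\|f/s\|\lesssim\|\nabla f\|,\qquad \|s^{-\theta-1}f\|_\inn\lesssim\|s^{-\theta}\nabla f\|_\inn+\|f\|_\inn\quad(\theta<3).
\end{equation}
The first holds for $f$ vanishing at infinity, because $s\partial_s\ln(s^7\js^{-5})\ge2$. For the Gagliardo--Nirenberg and Moser inequalities see \cite{t}.

\section{Linear stability}

The linearization of (\ref{main}) is $\phi_{tt}=\cL\phi$. We prove integrated local decay for it and allow a variable speed $\gamma$. No time derivative of $\gamma$ appears in the estimate, which is why we shall not need weighted norms of the data.

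\begin{lemma}\label{lin}
Let $\frac12\le\gamma(t,s)\le2$. Let $(\psi,\varpi)$ be a finite energy solution, not necessarily radial, of
\[
\psi_t=\gamma\varpi+f,\qquad \varpi_t=\gamma\cL\psi+g,
\]
and put $\omega=|\varpi|+|\nabla\psi|+|\psi|/s$. There is a quadratic functional $I[\psi,\varpi]\simeq\|\omega\|^2$ such that
\[
\frac{dI}{dt}+c\|\js^{-1}\omega\|^2+c\|s^{-3/2}\psi\|_\inn^2\le C\int\omega\Big(|g|+|\nabla f|+\frac{|f|}s+|\gamma_s|\omega\Big),
\]
with absolute constants $c,C>0$.
\end{lemma}

\begin{proof}
Integration by parts gives
\begin{equation}\label{en}
\frac12\frac d{dt}\int(\varpi^2+|\nabla\psi|^2)=\int(\varpi g+\nabla\psi\cdot\nabla f).
\end{equation}
Let $p=\Theta_s/(2\Theta)$. For the bounded function $\xi(s)$ chosen below, put $q=p\xi$ and $M=\int\varpi(\xi\psi_s+q\psi)$. We will have $|q|\lesssim s^{-1}$ and $|q_s|\lesssim s^{-2}$. Integrating by parts again,
\begin{equation}\label{mor}
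-\frac{dM}{dt}=\int\gamma\Big[\frac{\xi_s}2(\varpi^2+\psi_s^2)+\Big(\frac\xi s-\frac{\xi_s}2\Big)(|\nabla\psi|^2-\psi_s^2)-\frac{\cL q}2\psi^2\Big]+\dots
\end{equation}
The omitted terms contain $f$, $g$ or $\gamma_s$ and are bounded by the right side in the lemma.

By (\ref{bg}), $p=q_1/\xi_1$, where
\[
q_1=\frac y{4-y},\qquad \xi_1=\frac{4\sqrt{1-y}}{16+4y+y^2}.
\]
One finds $\Theta\,\partial_sq_1=-8K_0^4$, and therefore
\[
-\cL q_1=\frac{48y^4}{(4-y)^3},\qquad
\frac{\partial_s\xi_1}{\xi_1}=y^2\sqrt{1-y}\Big(\frac1{2(1-y)}+\frac{4+2y}{16+4y+y^2}\Big).
\]
So $\partial_s\xi_1\simeq\js^{-2}$. The function $\sqrt{1-y}/y$ has $s$-derivative $1-y/2$, so it lies between $s/2$ and $s$. Hence $s\,\partial_s\xi_1/\xi_1\le y+\frac34y(1-y)\le1$.

Next, $-\cL p=\frac{35}2s^{-3}+O(s^{-1})$ at the centre. At infinity $p=y+O(y^2)$ is a smooth function of $y$, while $y_s^2$ and $\cL y$ are $O(y^4)$. Thus $\cL p=O(s^{-4})$ there.

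Take $\xi=\xi_1+\theta$ with a small constant $\theta>0$. Then $-\cL q\gtrsim s^{-3}\js^{-1}$, and the bracket in (\ref{mor}) dominates
\[
\js^{-2}(\varpi^2+|\nabla\psi|^2)+s^{-3}\js^{-1}\psi^2 .
\]
Let $I$ be $M$ plus a large multiple of the energy in (\ref{en}), and use (\ref{hardy}).
\end{proof}

\section{Nonlinear results}

\subsection{Small perturbations}

\begin{theorem}\label{small}
There is $\varepsilon>0$ with the following property. Let the data $(\phi,\Pi)$ lie in $\cH_k$ for some $k\ge6$, with $E_1(0)\le\varepsilon$. Then (\ref{main})--(\ref{gam}) has a unique solution in $C(\mathbb R;\cH_k)$. It defines a vacuum metric (\ref{ansatz}) on $\mathbb R\times\mathbb R^4$, and:

(i) for $j=1,2$,
\[
\sup_tE_j(t)^2+\int_{\mathbb R}\|\js^{-1}Z\|_{H^j}^2\,dt\lesssim E_j(0)^2;
\]

(ii) as $t\to\pm\infty$,
\[
\sup_{r\ge0}\big(|B-B_0|+|A/A_0-1|+|\delta-\delta_0|\big)\to0;
\]

(iii) every causal geodesic is complete.
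\end{theorem}

The metric is smooth if the data lie in every $\cH_k$. The family evolved in \cite{bcg} has $\phi=0$ and a rapidly decaying $\Pi$ whose first nonsmooth term at the centre is $s^3$. It lies in $\cH_6$, so the theorem covers it at small amplitude.

The proof occupies this subsection and the next two. By time reversal we consider only $t\ge0$. We write $E=E_1$ and assume for now that $E\le\varepsilon_1$, a small absolute constant.

\emph{Notation.} With $\varrho=\min(s,1)$, set
\[
\omega_k=\sum_{j\le k}\varrho^{\,j-k}|\nabla^jZ|+\varrho^{-k}\frac{|\phi|}s\qquad(k\le2).
\]
By (\ref{hardy}), $\|\omega_k\|\simeq E_k$. In the inner region we use
\[
\tau=\ln s,\qquad |f|_j=\sum_{i\le j}|\partial_\tau^if|,\qquad X=(h,\ s^3\Pi,\ s^3\phi_s),
\]
and write $L^2_\tau$, $H^k_\tau$ for the unweighted spaces on $\tau\le0$. There
\[
\|f\|_\inn\simeq\|s^4f\|_{L^2_\tau},\qquad \omega_k\simeq s^{-3-k}|X|_k,\qquad |h|_{j+1}\lesssim|X|_j .
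\]
For $k=1,2$, Lemma~\ref{lin} will control the following quantities in $L^2_t$:
\[
a=\|s^{-1/2}X\|_{L^2_\tau}\simeq\|s^{-3/2}\omega_0\|_\inn,\qquad b_k=\|s^{1/2-k}h\|_{H^k_\tau},\qquad D_k=\|\js^{-1}\omega_k\|+a+b_k .
\]

\emph{Pointwise bounds.} The one-dimensional Sobolev inequality gives
\begin{equation}\label{pw}
|X|\lesssim E,\quad h^2\lesssim sa^2\quad(s\le1);\qquad |\phi|\lesssim Es^{-1/2},\quad \omega_0\lesssim E/s\quad(s\ge1).
\end{equation}
Every $B$-derivative of $K$ is $y$ times a smooth function of $(y,h)$. Hence $|K^2-K_0^2|\lesssim y|h|(K_0+|h|)$ and $|R|\lesssim yh^2$. It follows that $\int_0^\infty n|K^2-K_0^2|\,ds\lesssim E$ and $|\chi|\lesssim\omega_0$. Since $Q\ge0$, (\ref{mu}) yields
\begin{equation}\label{mub}
0\le\mu\lesssim\frac{\js}{s^2}\int_0^s\omega_0^2\,\Theta\,ds,\qquad\text{so}\quad \mu\lesssim\int_{-\infty}^\tau e^{-2(\tau-\tau')}|X|^2d\tau'\quad(s\le1).
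\end{equation}
Consequently
\begin{equation}\label{mupw}
\mu\lesssim\min(E^2,sa^2)\quad(s\le1);\qquad \mu\lesssim\min(E^2/s,\ ED_1)\quad(s\ge1),
\end{equation}
and (\ref{gam}) gives $|\ln\gamma|\lesssim E$. We take $\varepsilon_1$ so small that $|h|\le\frac14$, $\mu\le\frac12$ and $\frac12\le\gamma\le2$.

Let $\cc$ denote a function of $(y,h,\mu)$ that is smooth on the compact range relevant to the region considered. A sum followed by $\cc$ means that each monomial has its own such coefficient, and the square of a vector stands for all its quadratic monomials. In this notation (\ref{F}) reads $F=n^2y(\phi h+\mu+\mu\phi)\cc$. In the inner and outer regions respectively,
\begin{align}
s\gamma_s&=\gamma(s^2h+h^2+\mu)\cc,& s^4F&=(h^2+\mu h+s^2\mu)\cc,& \mu_\tau&=(\mu+X^2)\cc,\label{in}\\
\gamma_s&=\gamma(y^2\phi+y\mu)\cc,& F&=y^3(\phi^2+\mu)\cc,& \mu_s&=\big(y\mu+y^{-1}(\Pi,\phi_s,y\phi)^2\big)\cc.\label{out}
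\end{align}
In particular $|\nabla^i\gamma|\lesssim\varrho^{-i}$ for $i\le2$.

\emph{Commutation.} We apply Lemma~\ref{lin} to $(\partial^\alpha\phi,\partial^\alpha\Pi)$ for $|\alpha|\le k\le2$. The sources are
\begin{equation}\label{src}
f=[\partial^\alpha,\gamma]\Pi,\qquad g=[\partial^\alpha,\gamma]\cL\phi+\gamma[\partial^\alpha,\cL]\phi+\partial^\alpha(\nabla\gamma\cdot\nabla\phi+\gamma F).
\end{equation}
To control $\|s^{-3/2}\Pi\|_\inn$ we also apply it to $(\Pi,\cL\phi)$, for which $f=\gamma_s\phi_s+\gamma F$ and $g=2\gamma_s\Pi_s+\Pi\cL\gamma$. By (\ref{hardy}), the resulting bulk terms together dominate $D_k^2$.

The only linear source is $\gamma[\partial^\alpha,\cL]\phi=O(\js^{-2}\omega_{|\alpha|-1})$. It is absorbed by Cauchy--Schwarz if each order is given a much larger weight than the next. For $k=1,2$ we obtain functionals $I_k\simeq E_k^2$ with
\begin{equation}\label{Ik}
\frac{dI_k}{dt}+cD_k^2\lesssim\int\omega_k\nu_k,\qquad \nu_k=\sum_{i\le k}\big(|\nabla^{i+1}\gamma|\,\omega_{k-i}+\varrho^{\,i-k}|\nabla^iF|\big).
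\end{equation}

\begin{lemma}\label{nl}
For $k=1,2$ we have $\int\omega_k\nu_k\lesssim ED_k^2+a^2E_k^2+aE_kD_k$.
\end{lemma}

\begin{proof}
In the outer region, (\ref{pw}), (\ref{mupw}) and (\ref{out}) give
\[
|\mu_s|\lesssim\frac\mu s+E\omega_0,\qquad |\mu_{ss}|\lesssim\frac\mu s+E\omega_1,\qquad |\gamma_s|+|\gamma_{ss}|\lesssim\frac E{s^2},\qquad |\gamma_{sss}|\lesssim\frac E{s^2}+\frac{\omega_1}s .
\]
In $\nu_2$, the third derivative of $\gamma$ multiplies $\omega_0\lesssim E/s$. Differentiating $F$ in (\ref{out}) and using $|\phi|\le s\omega_0$, we get
\[
\nu_k\lesssim Es^{-2}\omega_k+s^{-3}\mu .
\]
Here $\mu\lesssim ED_1$, and $s^{-2}$ is square integrable in the outer region. So this region contributes $O(ED_k^2)$.

In the inner region, (\ref{in}) gives $|\mu|_j\lesssim\mu+|X||X|_{j-1}$ for $j=1,2$. Hence $|\cc|_1+|\gamma|_2\lesssim1$ and $|\cc|_2\lesssim1+|X|_1$. Together with $h^2+\mu\lesssim sa^2$, this yields
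\[
|s\gamma_s|\lesssim s(E+a^2),\qquad |s\gamma_s|_1\lesssim s(E+a^2)+|X|^2,\qquad |s\gamma_s|_2\lesssim s(E+a^2)+(s^2+|X|+\mu)|X|_1 .
\]
Applying the Leibniz rule to $s^4F$ in the same way, we find
\begin{align}
s^{4+k}\nu_k&\lesssim\sum_{i\le k}|s\gamma_s|_i|X|_{k-i}+|s^4F|_k\nonumber\\
&\lesssim s(E+a^2)|X|_k+|X|^2|X|_{k-1}+\sum_{i+j\le k}|h|_i|h|_j+s^3a^2.\label{four}
\end{align}
To bound $\|\nu_k\|_\inn$, multiply by $s^{-k}$ and take the $L^2_\tau$ norm. The first term gives $(E+a^2)\|\omega_k\|_\inn$, and the last gives $a^2$.

For the middle terms we use the Gagliardo--Nirenberg inequalities on unit $\tau$-intervals:
\[
\|X\|_{L^\infty}^2\|X\|_{H^{k-1}}\lesssim\|X\|_{L^2}^2\|X\|_{H^k},\qquad \big\||h|_i|h|_j\big\|_{L^2}\lesssim\|h\|_{L^\infty}\|h\|_{H^k}.
\]
On each interval $s$ is constant up to a fixed factor. Split the weight as $s^{-k}=(s^{-1/2})^2s^{1-k}$ in the first case and as $s^{-k}=s^{-1/2}s^{1/2-k}$ in the second. Summing squares over the intervals gives the bounds $a^2E_k$ and $ab_k$. Thus
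\begin{equation}\label{nuin}
\|\nu_k\|_\inn\lesssim E\|\omega_k\|_\inn+a^2E_k+ab_k+a^2 .
\end{equation}
Since $\|\omega_k\|_\inn\lesssim\min(E_k,D_k)$ and $a+b_k\le D_k$, the lemma follows.
\end{proof}

For $k=1$ the bound in Lemma~\ref{nl} is $O(ED_1^2)$, which is absorbed in (\ref{Ik}) for small $\varepsilon_1$. For $k=2$ we get $dI_2/dt+\frac c2D_2^2\lesssim a^2I_2$, and $\int a^2dt\lesssim E_1(0)^2$ by the case $k=1$. Gronwall's inequality then gives, as long as $E_1\le\varepsilon_1$,
\begin{equation}\label{apriori}
E_k(t)^2+\int_0^tD_k^2\,dt\le CE_k(0)^2,\qquad k=1,2.
\end{equation}

\subsection{Existence and higher regularity}

\emph{Local existence.} Let $k\ge5$, and let $\mathcal B_k$ be the space of functions that are $H^k$ on $s\le2$ and $W^{k,\infty}$ on $s\ge1$. It is a Banach algebra and acts on $H^k$ by multiplication. We claim that $F\in H^k$ and $\gamma,\nabla\gamma\in\mathcal B_k$ are Lipschitz functions of $(\phi,\Pi)$ on bounded subsets of $\cH_k\cap\{E_1\le\varepsilon_1\}$.

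On $s\le2$, both $\chi^2$ and $\nabla J$ are smooth functions of $(x,\phi,Z)$. The averaging operator
\[
f\mapsto s^{-8}\int_0^sf\,s^7ds=\int_0^1f(\theta x)\,\theta^7d\theta
\]
is bounded on $L^\infty$ and on $H^k$ of the ball, since $\|f(\theta\,\cdot)\|_{H^k}\lesssim\theta^{-4}\|f\|_{H^k}$. By (\ref{mu}), $\mu/s^2$ is built from $(\phi,Z,J)$ by this operator and smooth superpositions. Finally, $F$ and $\nabla\ln\gamma$ are smooth functions of $(x,\phi,\mu/s^2)$. Moser's inequalities give the claim on the ball, as well as
\begin{equation}\label{tame}
\|\gamma F\|_{H^k(s\le2)}+\|\nabla\gamma\|_{H^k(s\le2)}\le C(E_5)(1+E_k).
\end{equation}

On $s\ge1$, the one-dimensional Sobolev inequality gives
\begin{equation}\label{outsob}
\|\phi\|_{W^{k,\infty}}+\|sZ\|_{W^{k-1,\infty}}\lesssim E_k .
\end{equation}
Both integrals in (\ref{mu}) converge absolutely at infinity, and (\ref{outsob}) bounds their derivatives up to order $k$. So $s\mu$, $s^2(\ln\gamma)_s$ and $s^3F$ lie in $W^{k,\infty}$, with Lipschitz dependence. This proves the claim.

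Now solve (\ref{main}) by iteration, taking $\gamma$ and $\gamma_s\phi_s+\gamma F$ from the previous iterate. Each step is a linear symmetric hyperbolic system for $Z$. For $k\ge6$, the identity (\ref{en}) and the claim show that, for a short time, the iterates are bounded in $\cH_k$ and contract in $\cH_{k-1}$. As in \cite[Ch.~16]{t}, we obtain a unique solution in $C([0,T];\cH_k)$. If $E_1(0)\le\varepsilon_1/2$, then $T$ depends only on $E_k(0)$. The metric is regular at the centre, because $B/s^2$, $(A-1)/s^2$ and $\delta$ are regular radial functions.

\emph{Higher norms.} We show that, for $k\ge3$ and as long as $E_1\le\varepsilon_1$,
\begin{equation}\label{high}
\frac{dE_k}{dt}\le C(E_{k-1})(1+E_k).
\end{equation}
By (\ref{en}) and (\ref{src}), it suffices to bound
\[
\|\gamma F\|_{H^k}+\sum_{i+j\le k}\big\||\nabla^{i+1}\gamma||\nabla^jZ|\big\|
\]
by the right side of (\ref{high}).

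In the outer region, differentiate (\ref{out}) and use (\ref{outsob}). The functions $\mu$, $\gamma_s$ and $s^3F$ have $W^{k-1,\infty}$ norms at most $C(E_{k-1})$, and $W^{k,\infty}$ norms at most $C(E_{k-1})(1+E_k)$. This gives the bound there. In the inner region, for $k\ge6$, it follows from (\ref{tame}) and Moser's product inequality.

There remains the inner region for $k=3,4,5$. Take $\beta=1$ if $k=3$, and $\beta=5/3$ if $k=4,5$. Then $k\le3\beta$ and $\beta<2$. Call a function \emph{controlled} if its supremum is at most $C(E_{k-1})$ and its $H^k_\tau$ norm is at most $C(E_{k-1})(1+E_k)$.

By (\ref{hardy}), the function $s^{-\beta}X$ has $H^1_\tau$ norm $O(E_{k-1})$ and $H^k_\tau$ norm $O(E_k)$, so it is controlled. The strongest weight needed here is $s^{-2-\beta}$ on $\phi$, which is allowed because $\beta<2$. Next, (\ref{mub}) bounds $s^{-2\beta}\mu$ in $L^\infty\cap L^2_\tau$. Its equation in (\ref{in}) and Moser's inequalities then show, one derivative at a time, that it is controlled. By (\ref{in}) and integration from $\tau=-\infty$, the functions $s^{-2\beta}(\gamma-1)$ and $s^{1-2\beta}\gamma_s$ are controlled too. Hence, for $i+j\le k$,
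\[
\big\||\nabla^{i+1}\gamma||\nabla^jZ|\big\|_\inn\lesssim\big\|s^{3\beta-k}\,|s^{1-2\beta}\gamma_s|_i\,|s^{-\beta}X|_j\big\|_{L^2_\tau}\le C(E_{k-1})(1+E_k).
\]

Let $F_2(x)\phi^2$ be the quadratic Taylor term of $F$ at $\phi=\mu=0$. Its coefficient $F_2$ is smooth, and
\[
s^4(\gamma F-F_2\phi^2)=(\gamma-1)h^2\cc+\gamma(h^3+\mu h+s^2\mu)\cc .
\]
This is $s^{3\beta}$ times a controlled function, so it obeys the same bound. Lastly, Sobolev embedding on the unit ball of $\mathbb R^8$ gives
\[
\|\phi^2\|_{H^k}\lesssim\|\phi\|_{L^8}\|\phi\|_{W^{k,8/3}}\lesssim E_2E_k .
\]
This proves (\ref{high}).

For small $\varepsilon$, (\ref{apriori}) and continuity keep $E_1\le\varepsilon_1/2$ and keep $E_2$ bounded. By (\ref{high}) and induction on $k$, the higher norms stay finite on bounded time intervals. The solution is therefore global, and (\ref{apriori}) gives (i).

\subsection{Convergence and completeness}

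\emph{Proof of (ii).} By (\ref{apriori}), the function $\|\js^{-1}Z\|_{H^1}^2+\|\js^{-2}\phi\|^2$ is integrable in time. By (\ref{main}), its derivative is $O\big(E_1(E_2+\|\nu_1\|)\big)$. This is bounded, by the proof of Lemma~\ref{nl} and $b_1\lesssim a\lesssim E_2$. So the function tends to zero, and $\omega_1\to0$ in $L^2$ on bounded sets.

Sobolev's inequality and (\ref{mub}) now give $h,\mu\to0$ locally uniformly. The convergence is uniform on the whole slice, since $|h|\lesssim s^{-1/2}$ and $\mu\lesssim s^{-1}$ at infinity. In (\ref{gam}), the inner integral is $O(\|\omega_1\|_\inn)$ and the outer integrand is dominated by $Cs^{-2}$. Hence $\gamma\to1$ uniformly. Since $A=w^2(1-\mu)$ and $e^{-\delta}=\gamma w_0/A$, this proves (ii).

\emph{Proof of (iii).} Write
\[
g=N^2(-\gamma^2dt^2+ds^2)+R_1^2(\sigma_1^2+\sigma_2^2)+R_3^2\sigma_3^2,
\]
where $N=w_0/\sqrt A\simeq1$, $R_1=e^h\sqrt{1-y}/y$ and $R_3=e^{-2h}\sqrt{1-y}$. The constraint $\mathcal C=0$ says that $(\ln N)_t=2rB'h_t$. The pointwise bounds above, together with $|X|\lesssim sE_2$ in the inner region, give
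\begin{equation}\label{dg}
|h_t|+|h_s|+|N_t|+|N_s|+|\gamma_s|\le\min(C\varepsilon/s,\ C_2).
\end{equation}
Here $C$ is absolute and $C_2$ depends on $E_2(0)$.

By symmetry, a causal geodesic is governed by the Hamiltonian $\gamma W$, with $t$ as time, where
\[
W^2=p_s^2+N^2V,\qquad V=V_0+L_1^2/R_1^2+L_3^2/R_3^2 .
\]
Here $V_0\in\{0,1\}$, and $L_1,L_3$ are conserved angular momenta. Only geodesics with $L_1=L_3=0$ meet the centre. Affine length is $\int\gamma N^2W^{-1}dt$. With $\vartheta=p_s/W$, Hamilton's equations give $ds/dt=\gamma\vartheta$ and
\begin{align*}
\frac{d\ln W}{dt}&=-\vartheta\gamma_s+\tfrac12(1-\vartheta^2)\,\partial_t\ln(N^2V),\\
\frac{d(s\vartheta)}{dt}&=\gamma\vartheta^2-(1-\vartheta^2)\,s\Big[\gamma_s+\tfrac12(\gamma\partial_s+\vartheta\partial_t)\ln(N^2V)\Big].
\end{align*}
The terms with $1-\vartheta^2=N^2V/W^2$ are absent if $V=0$. By (\ref{dg}), $|d\ln W/dt|\lesssim\min(\varepsilon/s,C_2)$. In particular the geodesic exists for all $t$.

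On the monopole, $s\partial_s\ln R_1\ge\frac12$ and $s\partial_s\ln R_3\ge y/2$. Since $L_3^2/R_3^2$ is bounded for $s\ge1$, we obtain $-sV_s\ge cV-C_*$. Here $c>0$ is absolute and $C_*$ depends on the geodesic. So there are an absolute $c_1>0$ and a threshold $W_*\ge W(0)$ such that
\[
\frac{d(s\vartheta)}{dt}\ge c_1\qquad\text{whenever }W\ge W_* .
\]
Suppose $W(t_1)>W_*$, and let $t_0$ be the last earlier time with $W=W_*$. On $[t_0,t_1]$ we have $s\ge|s\vartheta|\ge c_1|t-t_*|$ for some $t_*$ in that interval. Therefore
\[
\ln\frac{W(t_1)}{W_*}\lesssim C_2+\varepsilon\ln(1+t_1).
\]
For small $\varepsilon$, $W$ thus grows at most linearly, and the affine length is infinite. This completes the proof of Theorem~\ref{small}. \qed

\subsection{Large perturbations}

As in \cite{bcg}, we leave $B$ unperturbed and give it an initial velocity. We make $E_1$ large by narrowing the pulse while its energy stays bounded.

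\begin{theorem}\label{large}
Let $\Phi\in C_c^\infty((0,1))$ be nonzero, and let $S>0$. There is $\eta_0>0$ such that, for all $0<\eta<\eta_0$ and $0<\ell\le S$, the data
\begin{equation}\label{shell}
B=B_0,\qquad P=\frac1{\ell\sqrt\eta}\,\Phi\Big(\frac{s-\ell}{\eta\ell}\Big)
\end{equation}
have the following properties. They are smooth and complete, and they satisfy $A>0$, so no symmetry orbit is initially trapped. Their maximal development contains a trapped three-sphere and is future null geodesically incomplete.
\end{theorem}

These data have $E_0\lesssim\ell\|\Phi\|_{L^2}$, and the proof gives $0\le1-A/A_0\lesssim\|\Phi\|_{L^2}^2$. By (\ref{mu}), the excess mass $\lim_{r\to\infty}r^2w_0\mu/2$, read off from the tail of $A$, is at most $E_0^2$. Since $\Phi$ can be arbitrarily small, collapse occurs at arbitrarily small energy and from any initial radius.

If instead we fix $\Phi$ and $\eta$ and let $\ell\to0$, then $E_0\lesssim\ell$ and $E_1\lesssim1$. By interpolation,
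\[
E_\sigma\lesssim\ell^{1-\sigma}\to0\qquad(0\le\sigma<1).
\]
\emph{Thus Theorem~\ref{small} is false if its hypothesis on $E_1$ is replaced by smallness of $E_\sigma$, for any $0\le\sigma<1$.}

\begin{proof}
Rescale lengths so that $\ell=1$. The background becomes a monopole with $m\in[1/S,\infty)$, whose radius function we now denote by $r_0(s)$. It converges to flat space as $m\to\infty$. Hence, on compact subintervals of $s>0$, the functions $\ln r_0$, $\ln w_0$ and $B_0$ are bounded with all derivatives, uniformly in $m$. All constants below are independent of $m$ and $\eta$.

On the initial slice, $\mu=0$ for $s\le1$ and
\[
-\partial_s\ln(1-\mu)=2r_0w_0P^2-2n(1-K_0^2)\lambda .
\]
So $0\le-\ln(1-\mu)\le2\int r_0w_0P^2ds\simeq\|\Phi\|_{L^2}^2$. Thus $0<A\le A_0$, and the slice is complete. At $s=1+\eta$ the upper bound is attained up to $O(\eta)$. Writing $\mu_+=\mu(1+\eta)$, we find a constant $d\in(0,1)$ such that, for small $\eta$,
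\begin{equation}\label{gap}
(r_0^2w_0)(1)\,\big(1-\sqrt{1-\mu_+}\big)\ge2d .
\end{equation}
Put $s_1=\sqrt d$. Since $r_0\le s$ and $w_0\le1$, we have $(r_0^2w_0)(s_1)\le d$.

Write the $(t,r)$ part of the metric as $-\Omega^2du\,dv$. The evolution equations are (cf.\ \cite{dh,ho})
\begin{equation}\label{dn}
(r^3)_{uv}=-\tfrac32\Omega^2rU,\qquad B_{uv}+\frac{3(r_uB_v+r_vB_u)}{2r}=\frac{\Omega^2U_B}{8r^2},\qquad (\ln\Omega)_{uv}=-\frac{3r_{uv}}{2r}-3B_uB_v .
\end{equation}
They propagate the constraint $(\Omega^{-2}r_v)_v=-2r\Omega^{-2}B_v^2$ and its counterpart in $u$.

Let $\zeta$ be signed arclength on the initial slice, measured from $s=1$, and set $v=-u=\zeta$ there. The shell is $0\le\zeta\le\eta'$, with $\eta'\simeq\eta$. On it,
\[
\Omega=1,\qquad r_v=-r_u=\tfrac12\sqrt A,\qquad B_u,B_v=O(\eta^{-1/2}).
\]
The difference of the two constraints gives $(\ln\Omega)_u=(\ln\Omega)_v=rPB_\zeta=O(\eta^{-1/2})$. The region $v\le0$ is exactly the monopole, with $\Omega=1$, and $s=1-u/2$ on $v=0$.

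We solve (\ref{dn}) in the strip $0\le v\le\eta'$, $-v\le u\le u_1$, where $u_1=2(1-s_1)$. Let $\bar r(u)=r_0(1-u/2)$ and $\bar B(u)=B_0(1-u/2)$, and make the bootstrap assumption
\begin{equation}\label{boot}
|\ln(r/\bar r)|+|B-\bar B|+|\ln\Omega|\le1 .
\end{equation}
The first equation in (\ref{dn}) shows that $r_u$, $r_v$ and $r_{uv}$ are $O(1)$. The second then gives
\[
(r^{3/2}B_v)_u=O(1+|B_u|),\qquad (r^{3/2}B_u)_v=O(1+|B_v|).
\]
With $G=\sup|B_v|$, integration in $v$ yields $|B_u|\lesssim1+\eta G+\eta^{-1/2}\mathbf 1_{u\le0}$. Integration in $u$ then yields $G\lesssim\eta^{-1/2}+\eta G$. Thus $G\lesssim\eta^{-1/2}$ and $\int|B_u|\,du\lesssim1$. The third equation now gives $(\ln\Omega)_v=O(\eta^{-1/2})$, and it also bounds $(\ln\Omega)_u$.

Integrating in $v$ across the strip, we see that the left side of (\ref{boot}) is $O(\eta^{1/2})$. For small $\eta$ this closes the bootstrap. The unknowns of the semilinear system (\ref{dn}) and their first derivatives stay bounded, with $r$ bounded below. Hence the solution exists in the whole strip.

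Finally, integrate the first equation in (\ref{dn}) along $v=\eta'$, and use the background identity $(r_0^2w_0)_s=2r_0U(B_0)$:
\begin{align*}
\tfrac23(r^3)_v(u_1,\eta')&=(r_0^2w_0)(1)\sqrt{1-\mu_+}-\int_0^{u_1}\bar r\,U(\bar B)\,du+O(\eta^{1/2})\\
&=(r_0^2w_0)(s_1)-(r_0^2w_0)(1)\big(1-\sqrt{1-\mu_+}\big)+O(\eta^{1/2}).
\end{align*}
By (\ref{gap}), this is at most $-d+O(\eta^{1/2})$. Also $r_u(u_1,\eta')=-\frac12w_0(s_1)+O(\eta)$. The volume of an orbit is proportional to $r^3$, so both null expansions of this orbit are negative for small $\eta$.

A globally hyperbolic vacuum spacetime with a noncompact Cauchy surface and a closed trapped surface is future null geodesically incomplete, by Penrose's theorem \cite{p}. This finishes the proof.
\end{proof}

\section{Conclusions}

In biaxial Bianchi IX symmetry, the KK monopole is asymptotically stable under perturbations that are small in the critical norm $E_1$. It is unstable in every Sobolev norm of lower order. This proves the return to equilibrium observed in \cite{bcg} and identifies the order of regularity at which it holds.

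The results also sharpen the caveat about BPS states made in \cite{bcg}. The first-order structure of the monopole gives the positive formula (\ref{mu}) for the excess mass, but it provides no energy barrier against collapse.

We have not obtained decay rates, and we have not shown that the collapsing solutions settle down to a KK black hole. Perturbations outside the symmetry class also remain open. Already in the triaxial case there is a second field, massive at infinity, to which Lemma~\ref{lin} does not apply.

\begin{thebibliography}{99}
\bibitem{gps} R. D. Sorkin, Phys. Rev. Lett. \textbf{51}, 87 (1983); D. J. Gross and M. J. Perry, Nucl. Phys. B \textbf{226}, 29 (1983).
\bibitem{h} S. W. Hawking, Phys. Lett. A \textbf{60}, 81 (1977).
\bibitem{bcg} P. Bizo\'n, T. Chmaj and G. Gibbons, Phys. Rev. Lett. \textbf{96}, 231103 (2006), gr-qc/0604043.
\bibitem{bcs} P. Bizo\'n, T. Chmaj and B. G. Schmidt, Phys. Rev. Lett. \textbf{95}, 071102 (2005).
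\bibitem{l} M. Lipert, arXiv:0910.1170.
\bibitem{dh} M. Dafermos and G. Holzegel, Adv. Theor. Math. Phys. \textbf{10}, 503 (2006).
\bibitem{ho} G. Holzegel, Adv. Theor. Math. Phys. \textbf{14}, 1245 (2010).
\bibitem{w} Z. Wyatt, arXiv:1706.00026; C. Huneau, A. Stingo and Z. Wyatt, arXiv:2307.15267.
\bibitem{abwy} L. Andersson, P. Blue, Z. Wyatt and S.-T. Yau, Anal. PDE \textbf{16}, 2079 (2023).
\bibitem{gp} G. W. Gibbons and M. J. Perry, Nucl. Phys. B \textbf{248}, 629 (1984).
\bibitem{mo} C. S. Morawetz, Proc. R. Soc. Lond. A \textbf{306}, 291 (1968).
\bibitem{c93} D. Christodoulou, Comm. Pure Appl. Math. \textbf{46}, 1131 (1993).
\bibitem{c91} D. Christodoulou, Comm. Pure Appl. Math. \textbf{44}, 339 (1991); \emph{The Formation of Black Holes in General Relativity} (EMS, 2009).
\bibitem{t} M. E. Taylor, \emph{Partial Differential Equations III} (Springer, 1996), Chs. 13 and 16.
\bibitem{p} R. Penrose, Phys. Rev. Lett. \textbf{14}, 57 (1965).
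\end{thebibliography}

\end{document}
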